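\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{mthm2}{Second Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\step}[1]{\par\vspace{0.1in}\noindent\textbf{#1}\par\nopagebreak}

\begin{document}

\title[Virtual Betti numbers and largeness of fibered manifolds]
{Virtual Betti numbers and largeness of fibered manifolds}
\author{Claude}
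\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that largeness of the fundamental group passes from a fiber of any dimension to the total space, whenever the base has dimension at most three or its fundamental group has no non-abelian free subgroup. This decides when the virtual first Betti number is infinite for every iterated bundle with fibers of dimension at most three, and extends Baykur's theorem on all virtual Betti numbers of fibered $4$-manifolds to dimension five. In contrast, we construct a $4$-manifold with infinite virtual first Betti number which has a mapping torus with finite virtual first Betti number. Its fundamental group is solvable, which disproves a conjecture of Bridson and Kochloukova.
\end{abstract}

\maketitle

\section{Introduction}

Manifolds in this paper are closed, connected, smooth and oriented unless we say otherwise. The \emph{virtual Betti number} $vb_i(X)$ is the supremum of $b_i$ over the finite covers of $X$; for a group one uses subgroups of finite index. Betti numbers do not decrease under finite covers. A group is \emph{large} if a subgroup of finite index surjects onto the free group $F_2$, and this forces $vb_1=+\infty$. By a \emph{tower} we mean a manifold $X$ with a sequence of fiber bundles
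\[ X=X_k\to X_{k-1}\to\cdots\to X_1\to X_0=\{\mathrm{pt}\}, \]
whose fibers $M_j\hookrightarrow X_j\to X_{j-1}$ have dimension $1$, $2$ or $3$. All fibered $4$-manifolds are towers, and so are all $5$-manifolds which fiber over a $2$- or $3$-manifold.

Baykur \cite{Bay} showed that, outside a few exceptional families, a $4$-manifold fibering over a $2$- or $3$-manifold has $vb_i=+\infty$ for $i=1,2,3$. The statement on $vb_1$ of surface bundles was obtained independently by Friedl and Vidussi \cite{FV}. Bundles over the circle were then settled by Li and Ni \cite{LN} for prime fibers and by Ni \cite{Ni} for reducible ones; see also Neofytidis \cite{Neo}. These results complete the picture in dimension four, and they rest on the structure of diffeomorphisms of surfaces and $3$-manifolds. We show that no such knowledge of the fiber is needed:

\begin{mthm}
\
\begin{enumerate}
\item Let $M\hookrightarrow X\to B$ be a fiber bundle with $M$ of any dimension. Suppose that $\dim B\leq 3$, or that $\pi_1(B)$ has no non-abelian free subgroup. Then $\pi_1(X)$ is large if and only if $\pi_1(M)$ or $\pi_1(B)$ is large.
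\item Let $X$ be a tower of dimension $n$. If every $\pi_1(M_j)$ is virtually polycyclic, then the Betti numbers of each finite cover of $X$ sum to at most $2^n$. Otherwise $\pi_1(X)$ is large and
\[ vb_1(X)=vb_{n-1}(X)=+\infty. \]
If in the latter case $n\geq3$ and every $\pi_1(M_j)$ is infinite, then also
\[ vb_2(X)=vb_{n-2}(X)=+\infty, \]
so for $n\leq5$ we have $vb_i(X)=+\infty$ for all $0<i<n$.
\end{enumerate}
\end{mthm}

\noindent For $n=4$, part (2) returns the known results above, including those on $vb_2^\pm$ (Remark~\ref{four}). Both dimension bounds are sharp. There is a bundle over a $4$-manifold with $\pi_1(M)$ free of rank $5$ and $vb_1(X)=0$, and there is an aspherical $6$-dimensional tower with large fundamental group and $vb_3=2$ (Remarks~\ref{base} and \ref{six}). The product of $S^3$ with a surface of genus two shows that the statement on $vb_2$ needs its extra hypothesis. The proof of (1) is purely group theoretic; a proof of this kind was asked for in \cite{Neo} for mapping tori of reducible $3$-manifolds.

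One would like to replace largeness in (1) by the weaker property $vb_1=+\infty$ (compare \cite{Kob}), and conclude that a mapping torus has infinite $vb_1$ as soon as its fiber does. This holds for fibers of dimension at most three, where the two properties agree. It fails in the very next dimension:

\begin{mthm2}
There is a $5$-manifold $X$ fibering over $S^1$ with fiber a $4$-manifold $M$, such that $vb_1(M)=+\infty$ while every finite cover of $X$ has $b_1=5$. Moreover, $\pi_1(M)$ is solvable.
\end{mthm2}

\noindent Bridson and Kochloukova \cite{BK} proved that finitely presented nilpotent-by-abelian-by-finite groups have finite $vb_1$, and conjectured the same for all finitely presented solvable groups. The group $\pi_1(M)$ is a counterexample.

Besides the theory of limit groups, the Main Theorem relies on the following three results. The first combines geometrization with the work of Agol, Wise, Kojima, Luecke and others.

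\begin{theorem}[\cite{Agol}; see \cite{AFW}]\label{low}
If $1\leq\dim M\leq3$, then either $\pi_1(M)$ is large, or $M$ is finitely covered by $S^1$, $S^2$, $T^2$, $S^3$, $S^1\times S^2$ or a $T^2$ bundle over $S^1$. In the second case $\pi_1(M)$ is virtually polycyclic.
\end{theorem}

\begin{theorem}[Button \cite{Bu1,Bu2}, Hagen--Wise \cite{HW}]\label{fbc}
For $2\leq r<\infty$, every group $F_r\rtimes\Z$ is large.
\end{theorem}

\begin{theorem}[\cite{BFH,BLM,Iv,Mc}]\label{tits}
Let $S$ be a finitely generated free group or a closed orientable surface group of genus at least two. A subgroup of $\Out(S)$ which does not contain $F_2$ has a finitely generated free abelian subgroup of finite index.
\end{theorem}

The main step is to show that every finitely generated large group virtually surjects onto a free or surface group in a way that is respected by a finite index subgroup of its automorphism group. Ni \cite{Ni} found such quotients for reducible $3$-manifolds. We obtain them in general from the first level of the Makanin--Razborov diagram \cite{BMR,KM,Se}, followed by a separability argument in the manner of Lubotzky \cite{Lub}.

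The group in the Second Main Theorem is an extension of $\Z^4$ by a group of locally constant functions on a Cantor set. Its finite presentation builds on Baumslag's metabelian example \cite{Bau} and the idea of tameness of Bieri and Strebel \cite{BS}. The strategy of propagating finitely many local relations on a Cantor set, with second homology controlling a central error, is also used for a different purpose in \cite{OAI}.

We prove the two theorems in Sections~\ref{s1} and \ref{s2}, which are independent of each other. Section~\ref{s3} discusses dimension four and the sharpness of the Main Theorem.

\section{Proofs}

\subsection{The proof of the Main Theorem.}\label{s1}\

\step{Free and surface quotients.}

A \emph{limit group} is a finitely generated group $L$ such that any finitely many non-trivial elements survive under a single homomorphism to a free group. We use the following facts about a non-abelian limit group $L$.
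\begin{itemize}
\item $L$ is torsion-free, its maximal abelian subgroups are malnormal, its abelian subgroups are finitely generated, and it splits non-trivially over an abelian (possibly trivial) subgroup \cite{KM,Se}.
\item Each finitely generated subgroup of $L$ is an intersection of subgroups of finite index \cite{Wi}.
\item If $L$ is freely indecomposable, it has a JSJ tree over abelian subgroups. All such trees have the same elliptic elements, and their non-abelian flexible vertex groups are fundamental groups of compact surfaces \cite[\S9.1]{GL}. Here a vertex group is \emph{flexible} if it fails to be elliptic in some abelian splitting of $L$.
\end{itemize}

\begin{proposition}\label{quot}
Let $N$ be a finitely generated large group. There are subgroups $J\lhd N_1\leq N$ with $[N:N_1]<\infty$ such that
\begin{itemize}
\item $S=N_1/J$ is a free group of finite rank at least two, or a closed orientable surface group of genus at least two, and
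\item a finite index subgroup of $\Aut(N)$ preserves both $N_1$ and $J$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $N_0\leq N$ be a finite index subgroup which surjects onto $F_2$. Embed $F_2$ in $SL_2(\C)$, and give $\Hom(N_0,F_2)$ the topology induced by the Zariski topology of the affine variety $\Hom(N_0,SL_2(\C))$. This space is Noetherian, so it has finitely many irreducible components, and $\Aut(N_0)$ permutes them. Choose a component $Z$ containing an epimorphism, and set
\[ J_0=\bigcap_{h\in Z}\ker h,\qquad L=N_0/J_0. \]
For $g\in N_0\setminus J_0$ the set $\{h\in Z: h(g)=1\}$ is closed and proper, and finitely many such sets cannot cover $Z$. So $L$ is a limit group. It surjects onto $F_2$, and hence contains $F_2$.

Since $N$ has only finitely many subgroups of each finite index, a finite index subgroup of $\Aut(N)$ preserves $N_0$ and $Z$, and therefore $J_0$. It thus suffices to find characteristic subgroups $L''\leq L'$ of $L$, with $L'$ of finite index and $L'/L''$ of the required type. If $L$ is a closed surface group, take $L''=1$ and let $L'$ correspond to an orientable characteristic finite cover.

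Suppose $L$ is not a closed surface group. We claim that it acts minimally on a tree $T$, without inversions or a global fixed point and with abelian edge stabilizers, so that the set of elliptic elements is invariant under $\Aut(L)$. If $L$ is a non-trivial free product, take the tree of a Grushko decomposition. Otherwise take a minimal JSJ tree. Automorphisms carry JSJ trees to JSJ trees, so they preserve the elliptic elements. If this tree were a point, then $L$, which has a non-trivial abelian splitting, would be flexible. It would then be a surface group, and a closed one since it is not free. This proves the claim.

By minimality $T/L$ is finite and every vertex of $T$ has valence at least two. Some vertex has valence at least three, since an action on a line would make $L$ solvable. At one vertex from each $L$-orbit choose two outgoing edges, or three if the valence permits. Let $e\neq e'$ be chosen edges at the same vertex. If $e'=ge$ for some $g\in L$, then $g\notin\Stab(e)$, and separability gives a finite index subgroup containing $\Stab(e)$ but not $g$. Let $L'$ be a characteristic finite index subgroup of $L$ contained in these finitely many subgroups. The chosen edges at each vertex then lie in distinct $L'$-orbits.

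As $L'$ is normal in $L$, every vertex of the finite connected graph $T/L'$ has valence at least two, and some vertex has valence at least three. Hence $\pi_1(T/L')$ is free of rank at least two. By Bass--Serre theory it equals $L'/L''$, where $L''$ is generated by the elliptic elements of $L'$. This subgroup is characteristic in $L$.
\end{proof}

\begin{theorem}\label{ext}
Let $N$ be a finitely generated normal subgroup of a group $G$, and suppose that $G/N$ does not contain $F_2$. If $N$ is large, then so is $G$.
\end{theorem}

\begin{proof}
Take $N_1$, $J$ and $S$ from Proposition~\ref{quot}. The subgroup $G_1\leq G$ normalizing $N_1$ and $J$ has finite index and contains $N_1$. Let $\overline G$ be its image in $\Aut(S)$. It is enough to show that $\overline G$ is large. Now $\overline G$ contains $\Inn(S)\cong S$, and $\overline Q=\overline G/\Inn(S)\leq\Out(S)$ is a quotient of $G_1/N_1$. The latter group maps to $G/N$ with finite kernel.

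First assume that $G/N$ is cyclic. Then $\overline Q$ is virtually cyclic, so $\overline G$ has a finite index subgroup isomorphic to $S$ or to some $S\rtimes\Z$. The group $S$ is large. If $S$ is free, $S\rtimes\Z$ is large by Theorem~\ref{fbc}. If $S$ is a surface group, $S\rtimes\Z$ is virtually the fundamental group of a closed oriented $3$-manifold and contains $F_2$, so it is large by Theorem~\ref{low}.

In general $\overline Q$ does not contain $F_2$, so by Theorem~\ref{tits} it has a finite index subgroup $\Z^k$ with $k\geq0$. The preimage of this subgroup in $\overline G$ is the last term of a chain
\[ S=H_0\lhd H_1\lhd\cdots\lhd H_k \]
of finitely generated groups with infinite cyclic quotients. Applying the cyclic case $k$ times shows that $H_k$, and hence $\overline G$, is large.
\end{proof}

\step{Bundles.}

We prove part (1). Let $G=\pi_1(X)$ and let $N$ be the image of $\pi_1(M)$, so that $G/N=\pi_1(B)$. If $\pi_1(B)$ is large, so is $G$. If it is not, then it does not contain $F_2$, by hypothesis or by Theorem~\ref{low}. The kernel of $\pi_1(M)\to N$ is the image of $\pi_2(B)$, which is central, and an epimorphism onto $F_2$ kills all central elements. So if $\pi_1(M)$ is large, then $N$ is large, and $G$ is large by Theorem~\ref{ext}.

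Conversely, let $\theta$ map a finite index subgroup $G'\leq G$ onto $F_2$. The finitely generated normal subgroup $\theta(N\cap G')$ of $F_2$ is trivial or of finite index. Accordingly $\pi_1(B)$ or $\pi_1(M)$ is large.

\step{Towers.}

We turn to part (2). Suppose first that all $\pi_1(M_j)$ are virtually polycyclic. A finite cover of $X$ is a tower whose fibers are finite covers $M_j'$ of the $M_j$. Each $M_j'$ is finitely covered by one of the manifolds listed in Theorem~\ref{low}, and each of those has the homotopy type of a complex with at most $2^{\dim M_j}$ cells. By transfer,
\[ \dim H^*(M_j';\mathcal V)\leq 2^{\dim M_j}\dim\mathcal V \]
for every local system $\mathcal V$ of finite dimensional $\Q$-vector spaces. The Leray--Serre spectral sequence and induction on the height of the tower now give the bound $2^n$.

Otherwise let $j$ be the first index for which $\pi_1(M_j)$ is not virtually polycyclic. This group is large by Theorem~\ref{low}. Virtually polycyclic groups are closed under quotients and extensions, so $\pi_1(X_{j-1})$ is one of them. By part (1), $\pi_1(X_j)$ is large, and so is $\pi_1(X)$, which surjects onto it. Thus $vb_1(X)=+\infty$, and Poincar\'e duality gives $vb_{n-1}(X)=+\infty$.

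\step{Finishing the proof.}

Assume now that $\pi_1(X)$ is large, that $n\geq3$, and that all $\pi_1(M_j)$ are infinite. By duality it remains to show that $vb_2(X)=+\infty$.

Note that $vb_2(X_j)=+\infty$ implies $vb_2(X)=+\infty$. Indeed, let $Y$ be the fiber of $X\to X_j$, and let $X'\to X_j'$ be the pull-back to a finite cover of $X_j$. The spectral sequence shows that the kernel of $H^2(X_j';\Q)\to H^2(X';\Q)$ has dimension at most $b_1(Y)$. We now distinguish three cases according to $X_1=M_1$.

If $\pi_1(X_1)$ is virtually polycyclic, then, being infinite, it is the fundamental group of a manifold which virtually fibers over $S^1$, by Theorem~\ref{low}. So some finite cover of $X$ fibers over $S^1$, as does every further finite cover $X'$. Let $\mu$ be the monodromy of $X'$ on the first cohomology of its connected fiber. The Wang sequence gives
\[ b_2(X')\geq\dim\operatorname{coker}(\mu-1)=\dim\ker(\mu-1)=b_1(X')-1, \]
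which is unbounded.

If $X_1$ is a $3$-manifold with large fundamental group, then $vb_2(X_1)=vb_1(X_1)=+\infty$.

In the remaining case $X_1$ is a surface of genus at least two, and $X_2$ exists because $n\geq3$. By Theorem~\ref{low}, $M_2$ has a characteristic finite cover $M'$ with $b_1(M')>0$. The group $\pi_1(X_2)/\pi_1(M')$ is an extension of $\pi_1(X_1)$ by a finite group $\Delta$. The centralizer of $\Delta$ has finite index and is a central extension of a surface group by a subgroup of $\Delta$. It splits over any subgroup of index $|\Delta|$ in that surface group. Consequently $X_2$ has finite covers $X_2'$ which are $M'$ bundles over surfaces $\Sigma_h$ of arbitrarily large genus $h$. The term $E_2^{1,1}$ of the spectral sequence survives, so an Euler characteristic count gives
\[ b_2(X_2')\geq\dim H^1\big(\Sigma_h;H^1(M';\Q)\big)\geq(2h-2)\,b_1(M'). \]
Hence $vb_2(X_2)=+\infty$, and the Main Theorem is proved. \qed

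\subsection{The proof of the Second Main Theorem.}\label{s2}\

Most of the work goes into the following statement. Homology is integral in this subsection.

\begin{theorem}\label{group}
There are a finitely presented solvable group $N$ with $vb_1(N)=+\infty$ and an automorphism $\Phi$ of $N$ such that every finite index subgroup of $N\rtimes_\Phi\Z$ has $b_1=5$.
\end{theorem}

\step{The coefficient group.}

\begin{lemma}\label{coef}
There are a polycyclic group $\Lambda=P\rtimes\langle c\rangle$, with $c$ of order two, and an automorphism $\phi$ of $\Lambda$ preserving $P$ and fixing $c$, such that:
\begin{itemize}
\item[(a)] $P^{\ab}\cong\Z/15$ with $c$ acting by $-1$, and the elements $x^{-1}cxc$, $x\in P$, generate $P$;
\item[(b)] the coinvariants $H_2(P)_c$ vanish;
\item[(c)] $vb_1(P)>0$;
\item[(d)] if $m\geq1$ and $P'\leq P$ is a $\phi^m$-invariant subgroup of finite index, then every $\phi^m$-invariant homomorphism $P'\to\Q$ is zero.
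\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta=e^{2\pi i/15}$ and $P_0=\Z[\zeta]\rtimes\langle\zeta\rangle$, with $c$ acting by complex conjugation on both factors. Since $1-\zeta$ is a unit, $P_0^{\ab}\cong\Z/15$, and $c$ acts on it by $-1$. Let $\phi_0$ fix $\langle\zeta\rangle$ and $c$, and multiply $\Z[\zeta]$ by the real unit $\zeta^3+\zeta^{-3}=(\sqrt5-1)/2$. No eigenvalue of this multiplication is a root of unity, so $P_0$ and $\phi_0$ satisfy (c) and (d). We arrange (b) by two central extensions.

Suppose that $\Lambda=P\rtimes\langle c\rangle$ is polycyclic with $P^{\ab}$ as in (a), and that $\phi$ preserves $P$ and fixes $c$. Let $A$ be either $H_2(P)$ or $H_2(P)_c$, with quotient map $q\colon H_2(P)\to A$. View $A$ as a $\Lambda$-module on which $P$ acts trivially. Extensions of $\Lambda$ by $A$ equipped with a splitting over $\langle c\rangle$ are classified by $H^2(\Lambda,\langle c\rangle;A)$. The finite groups $\Hom(P^{\ab},A)$ and $\Ext(P^{\ab},A)$ have odd order, so $\langle c\rangle$ has no higher cohomology with these coefficients. The spectral sequence of the split extension $\Lambda$ and the universal coefficient theorem therefore show that
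\[ H^2(\Lambda,\langle c\rangle;A)\cong H^2(P;A)^c\longrightarrow\Hom(H_2(P),A)^c \]
is onto with finite kernel. Together with the automorphism it induces on $A$, the map $\phi$ permutes the finitely many classes lying over $q$. A positive power of $\phi$ fixes one of them.

We obtain a polycyclic group $\widetilde P\rtimes\langle c\rangle$, with $\widetilde P$ a central extension of $P$ by $A$, and a lift of this power of $\phi$ which fixes $c$. Ganea's exact sequence \cite{Ga}
\[ A\otimes\widetilde P^{\ab}\to H_2(\widetilde P)\to H_2(P)\xrightarrow{\ q\ }A\to\widetilde P^{\ab}\to P^{\ab}\to0 \]
is $c$-equivariant, and it shows that $\widetilde P^{\ab}=P^{\ab}$. Property (c) passes to $\widetilde P$, and so does (d). Indeed, let $P'\leq\widetilde P$ have finite index $k$. The transfer $\widetilde P^{\ab}\to(P')^{\ab}$ sends $z\in A\cap P'$ to $z^k$. As $\widetilde P^{\ab}$ is finite, every homomorphism $P'\to\Q$ kills $A\cap P'$ and descends to the image of $P'$ in $P$.

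Apply this to $P_0$ with $A=H_2(P_0)$. The result $P_1$ has $H_2(P_1)$ a quotient of $A\otimes\Z/15$, so finite of odd order. Apply it again to $P_1$ with $A=H_2(P_1)_c$, and call the result $P$. Now both $\ker q$ and $A\otimes\Z/15$ have odd order with $c$ acting by $-1$. Their coinvariants vanish, and (b) follows.

Finally, the elements $x^{-1}cxc$ generate a normal subgroup of $P$. The quotient is solvable with abelianization $(P^{\ab})_c=0$, so it is trivial.
\end{proof}

\step{Groups of functions.}

Let $V$ be a finite dimensional $\F_2$-vector space with dual $V^*$. For $k=1,2$, let $E_k(V)$ be the additive group of polynomial functions $V^*\to\F_2$ of degree at most $k$. Identify $e\in E_k(V)$ with the function $\chi\mapsto c^{e(\chi)}$, and consider the following subgroups of the group of all functions $V^*\to\Lambda$:
\[ K_1[V]=P^{V^*}\rtimes E_1(V)\ \leq\ K[V]=P^{V^*}\rtimes E_2(V). \]
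They are polycyclic, hence finitely presented. For $V\subset W$, pulling back along $W^*\to V^*$ gives inclusions $K_1[V]\leq K_1[W]$ and $K[V]\leq K[W]$.

\begin{lemma}\label{lift}
\
\begin{itemize}
\item[(i)] For $k=1,2$, the group $P^{V^*}\rtimes E_k(V)$ is generated by $E_k(V)$ and the constant functions with values in $P$.
\item[(ii)] Let $\widetilde\Gamma\to\Gamma$ be a central extension and $\sigma\colon K_1[V]\to\Gamma$ a homomorphism. Every lift of $\sigma|_{E_1(V)}$ to $\widetilde\Gamma$ extends uniquely to a lift of $\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $f$ equal $x\in P$ on a subset $Y\subset V^*$ and $1$ elsewhere, and let $e\in E_1(V)$. Then $f^{-1}efe$ equals $x^{-1}cxc$ on $Y\cap\{e=1\}$ and $1$ elsewhere. By Lemma~\ref{coef}(a), the subgroup in question therefore contains all $P$-valued functions which are constant on a given intersection of affine hyperplanes and trivial off it. Each point of $V^*$ is such an intersection.

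(ii) The group $H_1(P^{V^*})$ has odd order, and the constant function $c$ acts on it by $-1$. So $H_p(E_1(V);H_1(P^{V^*}))=0$ for all $p$. By the K\"unneth formula, $H_2(P^{V^*})$ is the sum of a copy of $H_2(P)$ for each point and a copy of $P^{\ab}\otimes P^{\ab}$ for each pair of distinct points. The coinvariants of the first kind of summand under $E_1(V)$ vanish by Lemma~\ref{coef}(b). Those of the second kind vanish because an affine function separating the two points acts by $-1$.

Thus $E_1(V)\hookrightarrow K_1[V]$ induces isomorphisms on $H_1$ and $H_2$, and hence on $H^1$ and $H^2$ with coefficients in the kernel of $\widetilde\Gamma\to\Gamma$. The statement on $H^2$ shows that $\sigma$ lifts. The statement on $H^1$ shows that exactly one lift has the prescribed restriction.
\end{proof}

For $I\subset V$ we write $K[I]$, $K_1[I]$ and $E_k(I)$ for the groups attached to the span of $I$. The next lemma says that all relations in $K[V]$ follow from those involving at most four variables.

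\begin{lemma}\label{amalgam}
Let $\mathcal B$ be a basis of $V$ and $\Gamma$ a group. Suppose that we are given homomorphisms $K[I]\to\Gamma$, for all $I\subset\mathcal B$ with $|I|\leq4$, which are compatible with inclusions. Then they extend uniquely to a homomorphism $K[V]\to\Gamma$.
\end{lemma}

\begin{proof}
Denote all the given maps by $\sigma$. The square-free monomials of degree at most two in $\mathcal B$ form a basis of $E_2(V)$, and any two of them lie in a common $K[I]$ with $|I|\leq4$. So $\sigma$ extends uniquely to $E_2(V)$, and the uniqueness in the lemma follows from Lemma~\ref{lift}(i).

For existence we induct on $|\mathcal B|$, and may assume $|\mathcal B|\geq5$. Fix $z\in\mathcal B$ and let $\mathcal B'=\mathcal B\setminus\{z\}$. By induction $\sigma$ extends to $K[\mathcal B']$. For $f\in K_1[\mathcal B']$ and $y\in\F_2$, let $f^{(y)}$ be the function equal to $f$ on the hyperplane $\{z=y\}$ and to $1$ elsewhere. Cutting off in this way raises degrees by at most one, so $f^{(y)}\in K[V]$. Also $f=f^{(0)}f^{(1)}$.

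Let $\Gamma_y\leq\Gamma$ be generated by the elements $\sigma(f^{(y)})$ with $f\in K_1[\{x\}]$ and $x\in\mathcal B'$. A generator of $\Gamma_0$ and a generator of $\Gamma_1$ are images of functions with disjoint supports in some $K[\{x,x',z\}]$. So $\Gamma_0$ and $\Gamma_1$ commute, and multiplication
\[ \Gamma_0\times\Gamma_1\longrightarrow\Gamma_0\Gamma_1 \]
is a central extension. By Lemma~\ref{lift}(i) the groups $K_1[\{x\}]$ generate $K_1[\mathcal B']$, so $\sigma(K_1[\mathcal B'])\subset\Gamma_0\Gamma_1$.

The formula $f\mapsto(\sigma(f^{(0)}),\sigma(f^{(1)}))$ defines a lift of $\sigma$ on $E_1(\mathcal B')$. By Lemma~\ref{lift}(ii) it extends to a lift $(\tau_0,\tau_1)$ on $K_1[\mathcal B']$. The same formula defines a lift on $K_1[I]$ whenever $I\subset\mathcal B'$ and $|I|\leq3$. The uniqueness in Lemma~\ref{lift}(ii) gives
\begin{equation}\label{agree}
\tau_y(f)=\sigma(f^{(y)})\qquad\text{for } f\in K_1[I],\ I\subset\mathcal B',\ |I|\leq3.
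\end{equation}

Consider the subgroup
\[ D=\{f^{(0)}g^{(1)}: f,g\in K_1[\mathcal B']\}\cong K_1[\mathcal B']\times K_1[\mathcal B'] \]
of $K[V]$. It contains $P^{V^*}$, so it is normal and $K[V]=D\,E_2(V)$. Define a homomorphism $\rho\colon D\to\Gamma$ by $\rho(f^{(0)}g^{(1)})=\tau_0(f)\tau_1(g)$. It agrees with $\sigma$ on $D\cap E_2(V)$ by construction, and on each $D\cap K[I\cup\{z\}]$ with $I$ as in \eqref{agree}. We claim that
\[ \rho(ehe^{-1})=\sigma(e)\rho(h)\sigma(e)^{-1}\qquad\text{for } e\in E_2(V),\ h\in D. \]
It is enough to check this when $e$ is a monomial and $h=f^{(y)}$ with $f\in K_1[\{x\}]$, $x\in\mathcal B'$. Then $e$ and $h$ lie in a common $K[I\cup\{z\}]$ with $I\subset\mathcal B'$ and $|I|\leq3$, where the identity holds because $\sigma$ is a homomorphism.

Hence $he\mapsto\rho(h)\sigma(e)$ is a well defined homomorphism on $K[V]$. It agrees with $\sigma$ on $E_2(V)$ and on the constant functions, and so on every $K[I]$ with $|I|\leq4$ by Lemma~\ref{lift}(i).
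\end{proof}

\step{A finite presentation.}

Let $R=\F_4[t,(t^4-t)^{-1}]$, regarded as an $\F_2$-vector space. Let $p_1,\dots,p_4$ be the polynomials $t-a$ with $a\in\F_4$, and put $p_0=1$. The group $U=\langle p_1,\dots,p_4\rangle\cong\Z^4$ acts on $R$ by multiplication. Set
\[ K=\bigcup_{V\subset R,\ \dim V<\infty}K[V]. \]
This is a group of locally constant functions from the Cantor set $\Omega=\Hom(R,\F_2)$ to $\Lambda$, and it contains all locally constant functions $\Omega\to P$. It is solvable because $\Lambda$ is. The group $U$ acts on $K$, with $u\cdot K[V]=K[uV]$, and we define the solvable group
\[ N=K\rtimes U. \]

\begin{proposition}\label{fp}
The group $N$ is finitely presented.
\end{proposition}

\begin{proof}
Let $V_d\subset\F_4[t]$ consist of the polynomials of degree at most $d$. Let $\widehat N$ be the quotient of the free product $K[V_3]*U$ by the relations
\[ p_jfp_j^{-1}=p_j\cdot f\qquad(1\leq j\leq4), \]
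where $f$ runs over a finite generating set of $K[V_2]$. These make sense because $p_jV_2\subset V_3$. The group $\widehat N$ is finitely presented, and there is an evident homomorphism $\pi\colon\widehat N\to N$. We construct its inverse.

Let $\rho_2$ and $\rho_3$ be the natural maps from $K[V_2]$ and $K[V_3]$ to $\widehat N$. We claim that there are homomorphisms $\rho_d\colon K[V_d]\to\widehat N$ for all $d\geq3$, such that $\pi\rho_d$ is the inclusion and
\begin{equation}\label{rec}
\rho_d(p_j\cdot f)=p_j\,\rho_{d-1}(f)\,p_j^{-1}\qquad\text{for } f\in K[V_{d-1}],\ 0\leq j\leq4.
\end{equation}
For $j=0$ this says that $\rho_d$ extends $\rho_{d-1}$. The claim holds for $d=3$, so let $d\geq4$.

The right side of \eqref{rec} defines homomorphisms $\sigma_j\colon K[p_jV_{d-1}]\to\widehat N$. For $i\neq j$ we have $p_iV_{d-1}\cap p_jV_{d-1}=p_ip_jV_{d-2}$. For $g\in K[V_{d-2}]$, the inductive hypothesis gives
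\[ \sigma_j(p_jp_i\cdot g)=p_jp_i\,\rho_{d-2}(g)\,(p_jp_i)^{-1}=\sigma_i(p_ip_j\cdot g), \]
since $U$ is abelian. So $\sigma_i$ and $\sigma_j$ agree on $K[p_ip_jV_{d-2}]$.

The five subspaces $p_jV_{d-1}$ of $V_d$ are the kernels of five $\F_4$-linear functionals, namely the coefficient of $t^d$ and the values at the four points of $\F_4$. These are independent because $d\geq4$. Hence $V_d$ has an $\F_2$-basis $\mathcal B$ in which each element lies in at least four of the five subspaces, and each subspace is spanned by a subset of $\mathcal B$. Any four elements of $\mathcal B$ then lie in a common $p_jV_{d-1}$. The restrictions of the $\sigma_j$ therefore satisfy the hypothesis of Lemma~\ref{amalgam}, which yields $\rho_d$. The uniqueness in that lemma, applied to each $p_jV_{d-1}$ and to $V_d$, shows that $\rho_d$ extends every $\sigma_j$ and that $\pi\rho_d$ is the inclusion. This proves the claim.

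Given $f\in K$, choose a product $u$ of non-negative powers of the $p_j$ such that $u\cdot f\in K[V_d]$ for some $d\geq3$, and set $\rho(f)=u^{-1}\rho_d(u\cdot f)u$. By \eqref{rec} this is independent of $u$ and $d$, and it defines a $U$-equivariant homomorphism $K\to\widehat N$. It extends by the identity on $U$ to $\rho\colon N\to\widehat N$. We have $\pi\rho=\mathrm{id}$ by the claim, and $\rho\pi=\mathrm{id}$ on the generators of $\widehat N$.
\end{proof}

\step{Finishing the proof.}

\begin{proof}[Proof of Theorem~\ref{group}]
The ring $R$ has ideals $\mathfrak a$ of arbitrarily large finite index. For such an ideal, $O=\Hom(R/\mathfrak a,\F_2)$ is a finite $U$-invariant subset of $\Omega$ with $|O|=|R/\mathfrak a|$. Restricting functions to $O$ gives a homomorphism $N\to\Lambda^O\rtimes U$. Its image contains $P^O\times U'$ with finite index, where $U'$ is the kernel of the action of $U$ on $O$. By Lemma~\ref{coef}(c), $vb_1(N)\geq|O|$. Hence $vb_1(N)=+\infty$.

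Let $\Phi$ be the identity on $U$ and send $f\in K$ to $\phi\circ f$. This is an automorphism of $N$, because $\phi$ preserves $P$ and fixes $c$. We have
\[ G=N\rtimes_\Phi\langle s\rangle=K\rtimes(U\times\langle s\rangle),\qquad U\times\langle s\rangle\cong\Z^5. \]
Let $G'\leq G$ have finite index, let $\psi\colon G'\to\Q$ be a homomorphism, and choose $m\geq1$ with $s^m\in G'$. Fix $V$, and for $\chi\in V^*$ let $P_\chi\cong P$ be the corresponding factor of $P^{V^*}$. Conjugation by $s^m$ acts on $P_\chi$ as $\phi^m$, and it preserves both $P_\chi\cap G'$ and $\psi$. By Lemma~\ref{coef}(d), $\psi$ vanishes on $P_\chi\cap G'$.

The product of these subgroups has finite index in $K[V]$, so $\psi$ vanishes on $K[V]\cap G'$. As $V$ was arbitrary, $\psi$ factors through the image of $G'$ in $\Z^5$. Thus $b_1(G')=5$.
\end{proof}

It remains to realize $\Phi$ by a diffeomorphism. We use Kreck's theorem \cite[Theorem~2]{Kr} in the following form. Take two spin $4$-manifolds of equal Euler characteristic, with maps to $K(N,1)$ which are isomorphisms on $\pi_1$ and which represent the same class in $\Omega_4^{\mathrm{Spin}}(K(N,1))$. Then, after connected sum with sufficiently many copies of $S^2\times S^2$, there is an orientation preserving diffeomorphism between them which commutes up to homotopy with the maps to $K(N,1)$.

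By Proposition~\ref{fp} there is a compact spin $5$-dimensional handlebody $W$ with handles of index at most two and $\pi_1(W)=N$. Its boundary also has fundamental group $N$. The two maps $\partial W\to K(N,1)$ inducing the identity and $\Phi$ both extend over $W$, so both are null-bordant. Hence, for some $r$, the manifold $M=\partial W\,\#\,r(S^2\times S^2)$ has an orientation preserving diffeomorphism which induces $\Phi$ up to an inner automorphism. Its mapping torus $X$ has $\pi_1(X)\cong N\rtimes_\Phi\Z$. Theorem~\ref{group} completes the proof of the Second Main Theorem. \qed

\subsection{The range of the Main Theorem.}\label{s3}\

\begin{remark}\label{four}
Let $X$ be a $4$-dimensional tower with large fundamental group and with all $\pi_1(M_j)$ infinite. Then $vb_2^\pm(X)=+\infty$ as well. For a finite cover $X'$, with Euler characteristic $e$ and signature $\operatorname{sign}$, we have
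\[ b_2^\pm(X')=\tfrac12\big(e(X')\pm\operatorname{sign}(X')\big)+b_1(X')-1. \]
If $X$ is a mapping torus or a circle bundle, then $e$ and $\operatorname{sign}$ vanish. Otherwise $X'$ is an aspherical surface bundle over a surface, and $2|\operatorname{sign}|\leq e$ by Kotschick \cite{Ko}. In both cases $b_2^\pm(X')\geq b_1(X')-1$.
\end{remark}

\begin{remark}\label{base}
Part (1) fails for $4$-dimensional bases. Let $M=\#_5(S^1\times S^2)$. By Laudenbach \cite{La}, the group $Q=\pi_0\Diff^+(M)$ surjects onto $\Out(F_5)$ with finite kernel, so it is finitely presented. Let $W$ be a compact oriented $5$-dimensional handlebody with handles of index at most two and $\pi_1(W)=Q$. It has the homotopy type of a $2$-complex, so some map $W\to B\Diff^+(M)$ induces the identity on $Q$. This gives an $M$ bundle $X$ over $B=\partial W$.

Since $F_5$ has trivial center, it injects into $\pi_1(X)$, and conjugation maps $\pi_1(X)$ onto $\Aut(F_5)$ with finite kernel. The group $\Aut(F_5)$ has property (T) \cite{KNO}. So $vb_1(X)=0$, although $\pi_1(M)$ is large.
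\end{remark}

\begin{remark}\label{six}
The last assertion of part (2) fails for $n=6$. Let $Y$ be the $T^3$ bundle over $S^1$ whose monodromy is the companion matrix of $x^3-x-1$. Neither this matrix nor its exterior square has an eigenvalue of modulus one. So every finite cover $Y'$ of $Y$ has Betti numbers $1,1,0,1,1$. The aspherical tower $X=\Sigma_2\times Y$ has large fundamental group. Each of its finite covers is covered by some $\Sigma_h\times Y'$, and $b_3(\Sigma_h\times Y')=2$. Hence $vb_3(X)=2$. We do not determine for which towers $vb_i$ is infinite in the range $3\leq i\leq n-3$.
\end{remark}

\end{document}
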